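\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathtools,mathrsfs,enumitem,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\yd}[1]{{}^{#1}_{#1}\mathcal{YD}}
\newcommand{\ku}{\Bbbk}
\newcommand{\F}{\mathbb F}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\toba}{\mathscr B}
\newcommand{\Lc}{\mathcal L}
\newcommand{\Oc}{\mathcal O}
\DeclareMathOperator{\GK}{GKdim}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Coind}{Coind}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Aff}{Aff}

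\begin{document}
\title[Pointed Hopf algebras over solvable groups]{Affine pointed Hopf algebras of finite growth over solvable groups are Noetherian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Brown and Gilmartin asked whether an affine Hopf algebra of finite Gelfand--Kirillov dimension is Noetherian. We prove that this is so, in characteristic $0$, for every pointed Hopf algebra whose group of group-likes is solvable, with no hypothesis on the diagram or on the braiding. In particular, one implication of a conjecture of Andruskiewitsch, Heckenberger and Vendramin holds over all polycyclic groups. On the way we classify the simple Yetter--Drinfeld modules, supported on a generating class of a solvable group, whose Nichols algebra has finite Gelfand--Kirillov dimension.
\end{abstract}

\maketitle

\section{Introduction}

We work over an algebraically closed field $\ku$ of characteristic $0$. Our subject is the following question.

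\begin{question}\label{q:BG}\cite{BG}
Is an affine Hopf algebra of finite Gelfand--Kirillov dimension Noetherian?
\end{question}

For group algebras the answer is yes, by the theorems of Gromov and Hall. Pointed Hopf algebras were taken up by Andruskiewitsch, Heckenberger and Vendramin \cite{AHV2}. They conjectured that a post-Nichols algebra over a polycyclic-by-finite group is left Noetherian if and only if it is affine with finite $\GK$. They also answered Question \ref{q:BG} positively under three assumptions: the diagram is affine, the infinitesimal braiding is of diagonal type, and certain Dynkin diagrams do not occur. For solvable groups we remove all three.

\begin{theorem}\label{thm:main}
Let $H$ be an affine pointed Hopf algebra with $\GK H<\infty$. If the group $G(H)$ is solvable, then $H$ is Noetherian.
\end{theorem}

This is deduced from the next result. It applies to pre-Nichols and post-Nichols algebras alike, and so proves the `if' part of the conjecture for every polycyclic group.

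\begin{theorem}\label{thm:graded}
Let $\Gamma$ be a solvable group and let $R$ be a connected $\N_0$-graded Hopf algebra in $\yd{\ku\Gamma}$. If $R$ is affine and $\GK R<\infty$, then $R$ is left Noetherian.
\end{theorem}

The main obstacle comes from simple Yetter--Drinfeld modules whose support generates a non-abelian group, since they have no Weyl groupoid. We show that their Nichols algebras are either finite-dimensional or of infinite $\GK$.

\begin{theorem}\label{thm:simple}
Let $G$ be a solvable group generated by a finite conjugacy class $X$, $|X|>1$, and let $M\in\yd{\ku G}$ be finite-dimensional and simple with support $X$. Then $\GK\toba(M)<\infty$ if and only if $\dim\toba(M)<\infty$. This happens exactly for the following ten braided vector spaces:
\begin{enumerate}[leftmargin=5ex,label=\rm{(\roman*)}]
\item the affine racks $\Aff(3,2)$, $\Aff(5,2)$, $\Aff(5,3)$, $\Aff(7,3)$, $\Aff(7,5)$, with the cocycle $-1$;
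\item the tetrahedral rack, with the cocycle $-1$ or with the cocycle of \cite{HLV} that gives dimension $5184$;
\item the transpositions of $\mathbb S_4$, with either of the two cocycles equal to $-1$ on the diagonal, and the $4$-cycles of $\mathbb S_4$ with the cocycle $-1$.
\end{enumerate}
\end{theorem}

Here the two Galois conjugate cocycles in (ii) are counted once. The ten Nichols algebras are known to be finite-dimensional, see \cite{MS,AG,HLV}. That they are the only finite-dimensional ones was proved in \cite{AHV1}, after the case of prime dimension \cite{HMV}. From those two papers we borrow the idea of reducing modulo $p$ and filtering by a normal $p$-subgroup.

To apply this idea to growth, one has to know that finite $\GK$ forces a finite root system, also in positive characteristic and over non-abelian groups. For diagonal type in characteristic $0$ this was conjectured in \cite{AAH} and proved in \cite{AGI}. We prove it over finite groups in Section \ref{sec:walls}, by counting zeros of Shapovalov determinants in the spirit of Jantzen \cite{J}; for these determinants in diagonal type see \cite{HY}.

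Section \ref{sec:prelim} collects tools, and Theorem \ref{thm:simple} is proved in Section \ref{sec:simple}. In Section \ref{sec:core} we show that the core of $R$, an invariant introduced in \cite{AHV2}, is finite-dimensional; this gives Theorem \ref{thm:graded}. Theorem \ref{thm:main} follows in Section \ref{sec:pointed}. We do not settle the case of non-solvable groups, nor the `only if' part of the conjecture; see Section \ref{sec:remains}.

\subsection*{Conventions}
The field $\F$ is algebraically closed of characteristic $p\ge0$. Graded Hopf algebras in $\yd{\F\Gamma}$ are $\N_0$-graded and connected. Such an $A$ has \emph{polynomial growth} if $\dim A^{\le n}$ is bounded by a polynomial in $n$; for affine $A$ this means $\GK A<\infty$. Two Yetter--Drinfeld modules $U,W$ \emph{centralize} each other if $c^2=\id$ on $U\otimes W$. If $U$ is simple and finite-dimensional, every $g\in\supp U$ acts on $U_g$ by the same scalar $q_U$. We write $G'=[G,G]$. Our reference for Nichols algebras is \cite{HS}.

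\section{Preliminaries}\label{sec:prelim}

\subsection{Lower bounds on growth}

\begin{lemma}\label{lem:indep}
Let $A$ be a graded Hopf algebra in $\yd{\F\Gamma}$. Let $K_0\subset K_1\subset\cdots$ be $(\N_0\times\Gamma)$-graded subalgebras with $\Delta(K_j)\subset A\otimes K_j$, and let $v_j\in K_j\setminus K_{j-1}$ be homogeneous with
\[\Delta(v_j)\in v_j\otimes1+1\otimes v_j+A\otimes K_{j-1}.\]
Then the $2^m$ products $v_m^{e_m}\cdots v_1^{e_1}$, $e_j\in\{0,1\}$, are linearly independent.
\end{lemma}

\begin{proof}
Let $v_j$ have degree $(n,g)$, and let $0\ne b\in K_{j-1}$ be homogeneous. The component of $\Delta(v_jb)$ in $A\otimes(A/K_{j-1})^n$ is $g\cdot b\otimes\overline{v_j}\neq0$. Hence $v_jb\notin K_{j-1}$, and the claim follows by induction.
\end{proof}

\begin{lemma}\label{lem:prim}
Let $A$ be a graded Hopf algebra of polynomial growth and $P$ a finite-dimensional Yetter--Drinfeld submodule of primitive elements. If $V$ is a direct sum of some of the composition factors of $P$, then $\toba(V)$ has polynomial growth.
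\end{lemma}

\begin{proof}
Filter the subalgebra generated by $P$ by word length. The associated graded algebra is a pre-Nichols algebra of $P$, so $\toba(P)$ has polynomial growth. Passing to the semisimplification of $P$ can only lower the ranks of the quantum symmetrizers.
\end{proof}

\subsection{Root systems}
Let $V=\bigoplus_{i\in I}V_i$, $I=\{1,\dots,\theta\}$, with each $V_i\in\yd{\F G}$ simple and finite-dimensional. Then $\toba(V)$ is $\N_0^\theta$-graded, with $V_i$ in degree $\alpha_i$. We use the following facts from \cite[Chapters 13, 14]{HS}.

For $J\subset I$ put $V_J=\bigoplus_{j\in J}V_j$. Then $\toba(V)\simeq K_J\#\toba(V_J)$, where $K_J$ is the Nichols algebra of $\ad\toba(V_J)(V_{I\setminus J})$ over $\toba(V_J)\#\F G$. If this last module is finite-dimensional for $J=\{i\}$, the reflection $R_iV$ is defined, and as graded objects of $\yd{\F G}$
\begin{equation}\label{eq:refl}
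\toba(V)\simeq K_{\{i\}}\otimes\toba(V_i),\qquad \toba(R_iV)\simeq K_{\{i\}}\otimes\toba(V_i^*).
\end{equation}
In the second formula the degrees of $K_{\{i\}}$ are transformed by the simple reflection $r_i$ of $\Z^\theta$. The vertices $i\ne j$ are adjacent in the Dynkin diagram if and only if $V_i$ and $V_j$ do not centralize each other. We say that $V$ has a \emph{finite root system} if all iterated reflections are defined and there are finitely many real roots. In that case $\toba(V)$ has the Hilbert series of a tensor product of Nichols algebras of simple modules, one for each positive real root.

\begin{lemma}\label{lem:allrefl}
If $\toba(V)$ has polynomial growth, then all iterated reflections of $V$ are defined, and their Nichols algebras have polynomial growth.
\end{lemma}

\begin{proof}
Suppose that $(\ad V_i)^n(V_j)\neq0$ for all $n$. Lemma \ref{lem:indep}, applied to the subalgebras generated by the $(\ad V_i)^l(V_j)$ with $l\le n$, gives $2^m$ independent elements of degree $O(m^2)$. This is impossible. So $R_iV$ is defined, and \eqref{eq:refl} gives the rest.
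\end{proof}

The next theorem is read off from the classification in \cite[Theorem 2.1 and \S1]{HV1} and \cite[\S2]{HV2}.

\begin{theorem}\label{thm:HV}
Assume that $G$ is non-abelian and generated by $\supp V$, that $\theta\ge2$, and that $V$ has a connected Dynkin diagram and a finite root system. Then $\toba(V)$ is finite-dimensional. For fixed $\theta$ only finitely many Hilbert series occur, as $G$ and $\F$ vary.

If $\theta=2$ and $\supp V_1$ generates $G$, then $\supp V_2$ is commutative and one of the following holds.
\begin{enumerate}[leftmargin=5ex,label=\rm{(\alph*)}]
\item $\dim V_1=4$, $q_{V_1}=-1$, $\dim V_2=1$ and $q_{V_2}\ne1$.
\item $\dim V_1=3$, $|G'|=3$, and $q_{V_2}\neq1$ unless $p=2$. If moreover $\supp V_2=\{1\}$ and $\dim V_2>1$, then $\dim V_2=2$, $q_{V_1}=1$, and $x^2$ acts trivially on $V_2$ for $x\in\supp V_1$.
\end{enumerate}
\end{theorem}

The groups $\Gamma_2$, $\Gamma_4$ of \cite{HV1} do not enter the second part: a nilpotent group generated by one conjugacy class is cyclic.

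\section{Walls and finite root systems}\label{sec:walls}

\begin{theorem}\label{thm:finiteRS}
Let $G$ be a finite group and let $V\in\yd{\F G}$ be finite-dimensional and semisimple. If $\toba(V)$ has polynomial growth, then $V$ has a finite root system.
\end{theorem}

We keep these hypotheses during the section. Let $e$ be the exponent of $G$. Characters are power series in $t=(t_1,\dots,t_\theta)$ over the Grothendieck ring of $\yd{\F G}$. Put
\[\chi=\ch\toba(V),\qquad \log\chi=\sum_\gamma\Lc_\gamma t^\gamma,\qquad \Lc_{-\gamma}\coloneqq\Lc_\gamma^* .\]
We write $|\gamma|$ for the $\ell^1$-norm. By \eqref{eq:refl}, $\Lc_\gamma(V)=\Lc_{r_i\gamma}(R_iV)$ for all $\gamma\ne0$.

\subsection{The Shapovalov map}
Let $\mathbf H_J=\toba(V_J)\#\F G$ and $\mathbf H=\mathbf H_I$, with antipode $\mathcal S$ and projections $\pi_J\colon\mathbf H\to\mathbf H_J$. Let $s_1,\dots,s_\theta$ be units of a commutative $\F$-algebra, and let $\sigma$ act in degree $\gamma$ by $s^\gamma$. An \emph{$s$-module} over $\mathbf H_J$ is a $\Z^\theta$-graded module and comodule, bounded below and with finitely generated components, such that
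\begin{equation}\label{eq:YD}
\delta(hm)=h_{(1)}m_{(-1)}\sigma\mathcal S(h_{(3)})\otimes h_{(2)}m_{(0)}.
\end{equation}
Its components are Yetter--Drinfeld modules over $G$.

An $s$-module $Y$ over $\mathbf H_J$ gives two $s$-modules over $\mathbf H$, namely $\Ind Y=\mathbf H\otimes_{\mathbf H_J}Y$ and $\Coind Y=\mathbf H\,\square_{\mathbf H_J}Y$; compare \cite{RS}. Both are identified with $K_J\otimes Y$, the second through $b\otimes y\mapsto by_{(-1)}\otimes y_{(0)}$. There is a unique morphism $\Ind Y\to\Coind Y$ lying over the projections to $Y$. It is natural in $Y$ and is given by
\[\Sh_J(Y)(b\otimes y)=b_{(1)}y_{(-1)}\sigma\mathcal S(b_{(3)})\otimes\pi_J(b_{(2)})y_{(0)},\qquad b\in K_J .\]
We record three properties. In each of them $W\in\yd{\F G}$ is placed in degree $0$, and $\Sh(W)=\Sh_\emptyset(W)$.
\begin{enumerate}[leftmargin=6ex,label=\rm{(S\arabic*)}]
\item $\Sh_J(Y)$ is polynomial in the $s_l$, $l\notin J$, and is the identity when these are set to $0$.
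\item In degree $\gamma$, $\Sh(W)$ involves only monomials $s^\delta$ with $0\le\delta\le\gamma$. The coefficient of $s^\gamma$ is invertible, because $\mathcal S$ is bijective.
\item Let $Y$ be induced from $W$ to $\mathbf H_J$. By uniqueness, $\Sh(W)$ is $\Sh_J(Y)$ followed by $\id_{K_J}\otimes\Sh'$, where $\Sh'$ is the Shapovalov map of $W$ for $\mathbf H_J$.
\end{enumerate}

On an $s$-module over $\mathbf H$ put $u(m)=\mathcal S(m_{(-1)})m_{(0)}$. By \eqref{eq:YD}, $u(hm)=\sigma\mathcal S^2(h)u(m)$. Since $\mathcal S^{2e}=\id$, the natural operator $\Omega$, equal to $s^{-e\gamma}u^e$ in degree $\gamma$, commutes with $\mathbf H$. On a component $M_\gamma$ of minimal total degree it is the scalar $s^{-e\gamma}$.

\begin{lemma}\label{lem:casimir}
Let $M$ be an $s$-module over a field, with $\Omega=\id$. Then $\ch M=\chi\sum_\gamma m_\gamma t^\gamma$, where $m_\gamma=0$ unless $s^{e\gamma}=1$.
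\end{lemma}

\begin{proof}
If $M_\gamma\ne0$ has minimal total degree, then $s^{e\gamma}=1$. So $\Omega=\id$ on $\Ind M_\gamma$, and the morphism $\Ind M_\gamma\to M$ is bijective in degree $\gamma$. Repeat the argument with its kernel and cokernel.
\end{proof}

\subsection{Walls}
Now let $s$ be the coordinates of the torus $T=(\F^\times)^\theta$. For a prime divisor $Z\subset T$ define $a_Z(W)$ by letting $\chi\, a_Z(W)$ be the character of the cokernel of $\Sh(W)$ over the local ring of $Z$. The multiplicity of a simple object $U$ in a component of this cokernel is the order along $Z$ of a determinant. It is the determinant of $\Sh(W)$ on the space of morphisms from the projective cover of $U$ to that component.

We have $\Omega=\id$ on $\Ind W$, hence on $\Coind W$ and on the cokernel. Apply Lemma \ref{lem:casimir} to the layers of the cokernel. If $a_Z(W)\ne0$, we find $Z=\{s^{\gamma_0}=\xi\}$ with $\gamma_0\in\N_0^\theta$ primitive and $\xi$ a root of unity; we then write $Z\parallel\gamma_0$. Put $\gamma(Z)=k\gamma_0$, with $k\ge1$ minimal such that $\xi^{ke}=1$. Then $a_Z(W)$ is a power series in $t^{\gamma(Z)}$ without constant term, and the coefficient of $t^{\gamma(Z)}$ is the class of an object. If this coefficient is non-zero for some simple $W$, we call $Z$ a \emph{wall of degree $\gamma(Z)$}. The \emph{weight} of $\gamma=k\gamma_0$ is
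\[\omega(\gamma)=\tfrac1k\cdot\#\{\text{walls of degree }\gamma\}.\]

By (S1) and (S2), the $s_j$-degrees of the determinants add up to $[W]\,t_j\partial_{t_j}\chi$. Dividing by $\chi$ and separating the rays, we get
\begin{equation}\label{eq:count}
\sum_{Z\parallel\gamma_0}a_Z(W)=[W]\sum_{k\ge1}k\,\Lc_{k\gamma_0}t^{k\gamma_0}.
\end{equation}

Let $h(\tau)=\sum_n\dim\toba^n(V)\tau^n$, which converges for $|\tau|<1$. For primitive $\gamma_0$ put $g_{\pm\gamma_0}(u)=\sum_kk\dim\Lc_{k\gamma_0}u^k$. Let $W_0$ be the direct sum of the simple objects of $\yd{\F G}$, and $d_0=\dim W_0$.

\begin{lemma}\label{lem:analytic}
Each $g_{\gamma_0}$ continues to a non-negative real-analytic function on $(0,1)$, and
\[\log h(\tau)=\sum_{\gamma_0}\int_0^{\tau^{|\gamma_0|}}g_{\gamma_0}(u)\frac{du}u\qquad(0<\tau<1).\]
Moreover, the integral of $g_{\gamma_0}(u)\,du/u$ over $I_k=\{u:\frac14\le u^k\le\frac12\}$ is at least $\omega(k\gamma_0)/8d_0$.
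\end{lemma}

\begin{proof}
Take dimensions and set all $t_j=\tau$. Each $\chi\,a_Z(W_0)$ becomes a series with non-negative coefficients, and the sum of these series with weights $|\gamma_0|$ is $d_0\tau h'(\tau)$. So $a_Z(W)$ becomes an analytic function $\bar a_Z(W)\ge0$ on $(0,1)$. By \eqref{eq:count},
\[d_0\,g_{\gamma_0}(\tau^{|\gamma_0|})=\sum_{Z\parallel\gamma_0}\bar a_Z(W_0).\]
This gives the first two claims.

Let $Z$ be a wall of degree $\gamma$ for $W$, with residue field $\kappa$. The cokernel of $\Sh(W)$ over $\kappa$ starts in degree $\gamma$; choose a simple $U$ in that component. The submodule generated by $U$ is a quotient of $\Ind U$. It maps onto the image of $\Sh(U)$, because $\Sh(U)$ kills every graded subcomodule that is zero in the lowest degree. Therefore
\[\bar a_Z(W)\ge\tau^{|\gamma|}\bigl(\dim U-\bar a_Z(U)\bigr)\ge\tau^{|\gamma|}-\bar a_Z(U),\]
so that $\bar a_Z(W_0)\ge\tau^{|\gamma|}/2$. Hence $g_{\gamma_0}(u)\ge k\,\omega(k\gamma_0)u^k/2d_0$, and we integrate.
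\end{proof}

The next lemma replaces the root strings of Lie theory. Let $\varphi$ be Euler's function.

\begin{lemma}\label{lem:string}
Assume that $A=\toba(V_i)$ is finite-dimensional, with top degree $N$. Let $\beta\in\N_0^\theta$ be primitive with $\Lc_\beta=[M]$, where $M$ is simple and does not centralize $V_i$. Assume that $\ell=\gcd(\beta_l:l\ne i)$ is non-zero in $\F$ and prime to $e$. Then there is $d$ with $0<|d|\le2N+1$ such that
\[\omega(\beta+d\alpha_i)\ge\frac{\varphi(\ell)}{(2N+2)\,\ell}.\]
\end{lemma}

\begin{proof}
Write $\alpha=\alpha_i$ and $\beta=m\alpha+\ell\eta$ with $\eta_i=0$. Let $T'=\{s_i=1\}$, and let $T_c=\{s_i=1,\ s^\eta=c\}$, a prime divisor of $T'$. Fix a primitive $\ell$-th root of unity $\zeta$, and let $\mu_e$ be the group of $e$-th roots of unity in $\F$. We claim:
\begin{equation}\label{eq:claim}
\begin{gathered}
\text{some $T_c$, $c\in\zeta\mu_e$, lies in a wall of degree $\beta+d\alpha$,}\\
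\text{where $d=1$ or $-2N-1\le d<0$.}
\end{gathered}
\end{equation}
The lemma follows from this. Indeed, the cosets $\zeta\mu_e$ are disjoint for different $\zeta$, and a wall of degree $k\gamma_0=\beta+d\alpha$ contains at most $\ell/k$ of the $T_c$.

Let $Y$ be a finite-dimensional Yetter--Drinfeld module over $\mathbf H_{\{i\}}$, graded by $\Z\alpha$. By (S1), $\Sh_{\{i\}}(Y)$ is injective over $T'$. Take its cokernels at the $T_c$, $c\in\zeta\mu_e$, and keep only the degrees in $\beta+\Z\alpha$. Let $z(Y)$ be the sum of their characters. It is additive in $Y$, and it is a sum of characters of graded Yetter--Drinfeld modules over $\mathbf H_{\{i\}}$, namely of the layers of the cokernels.

We compute $z$ on the induced module $A\otimes W$. By (S1) and (S3), the determinants of $\Sh_{\{i\}}(A\otimes W)$ are those of $\Sh(W)$ with the factors depending only on $s_i$ removed. Suppose that $Z$, not parallel to $\alpha$, contains $T_c$. Then $s^{e\gamma(Z)}=1$ on $T_c$, so $\gamma(Z)\in\Z\alpha+\ell\N\eta$. Hence
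\[z(A\otimes W)=\ch A\cdot\sum_Z m_Z\,a_Z(W)_{\gamma(Z)}\,t^{\gamma(Z)},\]
where $Z$ runs over the walls with $\gamma(Z)\in\beta+\Z\alpha$ and $m_Z$ is the total multiplicity of our $T_c$ in $Z\cap T'$. A wall of degree $\beta$ has the form $\{s^\beta=\lambda\}$ with $\lambda\in\mu_e$, and has $m_Z=1$ by the hypothesis on $\ell$. By \eqref{eq:count}, these walls together contribute $\ch A\cdot[W][M]t^\beta$.

Assume that \eqref{eq:claim} fails. Then $z(A\otimes W)$ vanishes in the degrees $\beta+d\alpha$ for $-N-1\le d<0$, and
\[z(A\otimes W)_\beta=[W][M],\qquad z(A\otimes W)_{\beta+\alpha}=[V_i][W][M].\]
For simple $W$ let $L(W)$ be the simple quotient of $A\otimes W$. Then $z(L(W))$ vanishes in the same range. The other composition factors of $A\otimes W$ are modules $L(W')$ shifted by $j\alpha$, with $1\le j\le N$. Therefore $z(L(W))_\beta=[W][M]$.

Take $W=\F$, the unit object. Then $L(\F)=\F$, and the only factor with $j=1$ is $L(V_i)$. Thus
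\[[V_i][M]=z(A\otimes\F)_{\beta+\alpha}=z(\F)_{\beta+\alpha}+[V_i][M].\]
So $z(\F)$ equals $[M]$ in degree $\beta$ and vanishes in the degrees $\beta\pm\alpha$. We have obtained a graded Yetter--Drinfeld module over $\mathbf H_{\{i\}}$ having $M$ as a component, on which $V_i$ acts and coacts by zero. For $v\in V_i$ and $m'\in M$, equation \eqref{eq:YD} applied to $vm'=0$ reads $(\id-c^2)(v\otimes m')=0$. This is a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{thm:finiteRS}}
Suppose that there are infinitely many real roots. We may assume that the Dynkin diagram is connected, so that $\theta\ge2$. As $\yd{\F G}$ has finitely many simple objects, the Weyl groupoid has finitely many objects. The automorphism group of the object $V$ is then an infinite subgroup of $GL_\theta(\Z)$, so it contains an element $w$ of infinite order. Passing to a power, we assume that $w\equiv\id$ modulo $e\cdot\max(p,1)$ and that every vector is either fixed by $w$ or has an infinite orbit. Note that $\Lc_{w\gamma}=\Lc_\gamma$ and $g_{w\gamma_0}=g_{\gamma_0}$.

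Some $\alpha_j$ has an infinite orbit; let $i$ be adjacent to $j$. If $w$ fixes $\alpha_i$, we replace $V$ by $R_jV$. So we may assume that both $\alpha_i$ and $\alpha_j$ have infinite orbits.

\emph{Step 1.} Consider finitely many pairs $(\gamma_r,J_r)$, where $\gamma_r$ is primitive with infinite orbit and $J_r\subset(0,1)$ is an interval with $\sup J_r<1$. Assume that $J_r$ and $J_{r'}$ do not overlap if $r\ne r'$ and $\gamma_r$, $\pm\gamma_{r'}$ lie in one orbit. Then
\begin{equation}\label{eq:bound}
\sum_r\int_{J_r}g_{\gamma_r}(u)\frac{du}u\le C,
\end{equation}
with $C$ depending only on $V$ and $w$.

Indeed, choose $\Lambda>1$ bounding the norms of $w^{\pm1}$, and let $\tau=\exp(-1/n)$. Then $J_r\subset(0,\tau^{|w^m\gamma_r|})$ for $0\le m\le\log n/\log\Lambda-O(1)$. By Lemma \ref{lem:analytic}, $\log h(\tau)$ is at least $\log n/\log\Lambda-O(1)$ times the left side of \eqref{eq:bound}. On the other hand $\log h(\tau)=O(\log n)$.

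\emph{Step 2.} The integral of $g_{\alpha_i}(u)\,du/u$ over $(0,1)$ is $\log\dim\toba(V_i)$. By \eqref{eq:bound}, $\toba(V_i)$ is finite-dimensional.

Let $\alpha$ be $\alpha_i$ or $\alpha_j$. If $|w^m\alpha|$ grew polynomially in $m$, the vectors $w^m\alpha$ alone would give $\log h(\exp(-1/n))\ge n^\epsilon$ for some $\epsilon>0$ and all large $n$. So the minimal polynomial of $w$ on $\alpha$ has a non-cyclotomic irreducible factor. Its constant term is $\pm1$, so by Kronecker's theorem it has roots both inside and outside the unit circle. Thus $\alpha$ has non-zero components $\alpha^+$ and $\alpha^-$ in the expanding and the contracting subspace of $w$.

\emph{Step 3.} Let $\beta_n=\pm w^n\alpha_j\in\N_0^\theta$. Then $\Lc_{\beta_n}$ is $[V_j]$ or $[V_j^*]$, and the $j$-th coordinate of $\beta_n$ is $\pm1$ modulo $e\cdot\max(p,1)$. So Lemma \ref{lem:string} applies, with $\ell\le\Lambda^n$. Recall that $\varphi(\ell)/\ell\gg1/\log\log\ell$. We get vectors $\gamma_n=\beta_n+d_n\alpha_i$, with $d_n\neq0$ bounded, such that $\omega(\gamma_n)\ge c/\log n$ for large $n$. Here and below $c$ denotes positive constants.

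Put $\nu(\gamma)=\min_{m\in\Z}|w^m\gamma|$. There is $\rho>1$ such that $|\gamma_n^+|\ge c\rho^n$ and $|\gamma_n^-|\ge c$ for large $n$. For small $\epsilon>0$, estimate $w^m\gamma_n$ by its expanding component if $m\ge-\epsilon n$, and by its contracting component otherwise. This gives
\[\rho_1^{\,n}\le\nu(\gamma_n)\le\Lambda^{2n}\]
for some $\rho_1>1$ and all large $n$. So for a large integer $D$ the vectors $\gamma^{(r)}=\gamma_{D^r}$ satisfy $\nu(\gamma^{(r+1)})\ge2\nu(\gamma^{(r)})$ and $\omega(\gamma^{(r)})\ge c/r$.

Write $\gamma^{(r)}=k_r\gamma^{(r)}_0$ with $\gamma_0^{(r)}$ primitive. If two of the $\gamma_0^{(r)}$ lie in one orbit up to sign, the corresponding $k_r$ differ by a factor at least $2$, so the intervals $I_{k_r}$ do not overlap. Now Lemma \ref{lem:analytic} and \eqref{eq:bound} show that $\sum_r1/r$ converges, which is absurd. \qed

\section{Simple modules over solvable groups}\label{sec:simple}

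In this section we prove Theorem \ref{thm:simple}. We assume that $\toba(M)$ has polynomial growth and show that $M$ is in the list. Fix $x\in X$ and put $q=q_M$.

\subsection{Reduction to a finite group}\label{ss:finite}
This step does not use solvability. The centre $Z$ of $G$ has finite index, so $G'$ is finite. Put $m=|G/Z|\,|G'|$; then $g^m=x^{nm}$ for all $g\in x^nG'$.

Since $\dim M\ge2$, we have $\toba(M)\ne T(M)$. A homogeneous relation of minimal degree $n\ge2$ is primitive in $T(M)$, hence is fixed by the square of the antipode. The latter acts on $(M^{\otimes n})_g$ as $q^{-n}g$. Taking $m$-th powers gives $q^{n(n-1)m}=1$. So $q$ is a root of unity. If $x$ has infinite order, we divide $G$ by a central power of $x$ that acts trivially on $M$. Thus we may assume that $G$ is finite.

\subsection{Reduction modulo $p$}
The group $G$ is solvable and not nilpotent, so its Fitting subgroup is not hypercentral. Hence there are a prime $p$ and a normal $p$-subgroup $N\neq1$ with $[N,G]=N$. Take $N$ minimal. Then every normal subgroup of $G$ properly contained in $N$ is hypercentral, and so is centralized by all $p'$-elements. This applies to the Frattini subgroup $\Phi$ of $N$.

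Let $\Oc$ be a valuation ring of $\ku$ whose residue field $\F$ has characteristic $p$. Choose a graded $G$-stable $\Oc$-lattice in $M$, and let $A$ be the reduction of the $\Oc$-subalgebra of $\toba(M)$ that it generates. Then $A$ is a graded Hopf algebra in $\yd{\F G}$ with the Hilbert series of $\toba(M)$. We write $\overline M=A^1$, and $\bar q$ for the image of $q$.

As in \cite{HMV,AHV1}, filter $A\#\F G$ by the powers of the Hopf ideal generated by the elements $n-1$, $n\in N$. The associated graded Hopf algebra is $A'\#\F[G/N]$. The primitive elements of $A'$ include:
\begin{itemize}[leftmargin=4ex]
\item the coinvariants $Y=\overline M_N\neq0$, supported on the image of $X$, whose composition factors $Y_0$ have $q_{Y_0}=\bar q$;
\item the module $E=(N/\Phi)\otimes\F$, with support $\{1\}$ and the conjugation action.
\end{itemize}
The algebra $A'$ has polynomial growth. By Lemma \ref{lem:prim} and Theorem \ref{thm:finiteRS}, \emph{every direct sum of composition factors of the primitive elements of $A$, or of $A'$, has a finite root system.}

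\subsection{The case where $G/N$ is abelian}
Here $G=N\langle x\rangle$, and $x-1$ is bijective on $N/\Phi$. By minimality $N/\Phi$ is irreducible. So $N/\Phi\simeq\F_Q$, with $Q=p^r$, and $x$ acts as multiplication by a generator $\omega\neq1$ of this field. We get a braided vector space of diagonal type with finite root system. It has a basis $a_1,\dots,a_r,y$, where the $a_i$ have trivial degree, $y$ has degree $x$, and
\[x\cdot a_i=\omega_ia_i,\quad\omega_i=\omega^{p^{i-1}},\qquad x\cdot y=\bar qy .\]

The Nichols algebra of the $a_i$ is $\F[a_1,\dots,a_r]/(a_i^p)$. The corresponding algebra $K_J$ is $\toba(L)$, where $L$ has the basis $e_j=(\ad a)^jy$, with $j\in\{0,\dots,p-1\}^r$. In multi-index notation,
\[\delta(e_j)=\sum_{l\le j}\binom jl(1-\omega)^la^lx\otimes e_{j-l}.\]
Identify $e_j\otimes e_l$ with $u^jv^l$ in $\F[u_i,v_i]/(u_i^p,v_i^p)$. The braiding of $L$ is then $\bar q$ times the substitution
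\[u_i\mapsto(1-\omega_i)u_i+v_i,\qquad v_i\mapsto\omega_iu_i .\]
This fixes $u_i+v_i$ and sends $u_i$ to $-\omega_iu_i+(u_i+v_i)$.

Consider the component of $L\otimes L$ that has degree $p-1$ in each pair $u_i,v_i$. It has dimension $Q$, and by the above the eigenvalues of $c$ on it are $\bar q(-\omega)^j$, $0\le j<Q$. So the corresponding component of $\toba^2(L)$ has dimension at least $Q-\varrho$, where
\[\varrho=\#\{0\le j<Q:\ \bar q(-\omega)^j=-1\}.\]

The finite root system bounds this dimension from above. The component is spanned by products of two root vectors of degree $1$ in $y$, and at most one root vector of degree $2$ in $y$. For odd $p$ the latter does not exist, since its degree would be twice a root. Hence
\[\varrho\ge(Q-1)/2\quad(p\text{ odd}),\qquad \varrho\ge Q/2-1\quad(p=2).\]
On the other hand $\varrho\le(Q-1)/m+1$, where $m$ is the order of $-\omega$, and equality forces $\bar q=-1$.

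For odd $p$ we have $m\neq2$, and this leaves $(Q,m)=(5,4)$, $(7,3)$ and $m=1$, always with $\bar q=-1$. If $m=1$, then $Q=p$ and $\omega=-1$. Both reflections then preserve the Dynkin diagram, and the Cartan entries are $1-p$ and $-1$; so $p=3$. In all these cases $N$ is cyclic, and $x$ acts by $\omega\ne1$ on each of its factors, so $\Phi=1$. Then $C_G(x)=\langle x\rangle$, and $M$ is one of the racks in (i) with the constant cocycle $q$.

For $p=2$ the inequalities leave only $Q=4$, with $\bar q^3=1$.

\subsection{The case where $G/N$ is non-abelian}
The module $E$ has a non-trivial composition factor $W$. It has $q_W=1$ and does not centralize $Y_0$. By Theorem \ref{thm:HV}, $p=2$ and $G'=N\rtimes P$ with $|P|=3$.

If $P$ centralized $N$, it would be a normal subgroup with $[P,G]=P$ and $G/P$ non-abelian. The argument just given, applied to $P$, would then show $3=2$. So $[N,P]\ne1$. This subgroup is normal in $G$, and minimality gives $[N,P]=N$.

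Hence $P$ has no fixed points on $N/\Phi$, which is therefore irreducible. Also $\dim W>1$. By Theorem \ref{thm:HV}(b), $\bar q=1$ and $x^2$ acts trivially on $W$. As $x^2$ is central in $G/N$, it acts trivially on $N/\Phi$. So $N/\Phi$ is the two-dimensional simple $\F_2\mathbb S_3$-module.

\subsection{The racks for $p=2$}
In both cases with $p=2$ we have $|N/\Phi|=4$ and $N=[N,P]$ for a group $P$ of odd order; in the first case $P$ is generated by the odd part of $x$. Since $P$ centralizes $\Phi$, so does $N$, and $\Phi=N'$. Thus $|\Phi|\le2$.

In the first case $G/\Phi=\F_4\rtimes\langle x\rangle$. In the second, $G/\Phi$ embeds in $\mathbb S_4\times G/G'$, and $x$ maps to an odd permutation. So the class of $x$ in $G/\Phi$ is the tetrahedral rack, or the transpositions or the $4$-cycles of $\mathbb S_4$. In each case the centralizer of $x$ in $G/\Phi$ is abelian.

The group $\Phi$ acts on $M$ by signs, so $\overline M$ is a Yetter--Drinfeld module over $G/\Phi$. It cannot have two composition factors, since in Theorem \ref{thm:HV} the second support is commutative. So $X$ is one of these three racks and $\dim M_x=1$.

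\subsection{The cocycles}
Now $\overline M$ is simple. The algebra $\toba(M)$ and its lattice are direct sums over the Hurwitz orbits on the $X^n$. On the span of the orbit $O$ of a pair $(x,y)$, the map $(-c)^{|O|}$ is a scalar $\mu_O$, and $\id+c$ is injective if and only if $\mu_O\ne1$. For $y=x$ we have $\mu_O=-q$.

If $\mu_O\ne1$ but $\bar\mu_O=1$, then $A^2$ contains a non-zero primitive element of degree $xy$. If $xy$ is not central, a composition factor containing this degree does not centralize $\overline M$. By Theorem \ref{thm:HV} we conclude:
\begin{equation}\label{eq:rigid}
\text{if $|X|\ge4$, $xy\notin Z(G)$ and $\bar\mu_O=1$, then $\mu_O=1$.}
\end{equation}

\emph{Affine racks.} For $p=5,7$, \eqref{eq:rigid} with $y=x$ gives $q=-1$. Let $p=3$ and suppose that $q\neq-1$. The squares of the three basis vectors span a module of primitive elements of $A$, on which $x$ has the eigenvalue $-1$. So it has a composition factor $W$ that does not centralize $\overline M$, with $q_W=1$. This contradicts Theorem \ref{thm:HV}(b).

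\emph{Transpositions.} The subrack $\Aff(3,2)$ gives $q=-1$, by the previous case. In the enveloping group of $X$, the centralizer of $x=(12)$ is generated by $x$ and $x'=(34)$, and $x'^2=x^2$. So $x'$ acts on $M_x$ by $\pm1$. These are the two cocycles in (iii).

\emph{The tetrahedral rack and the $4$-cycles.} Put $n=3$, respectively $n=4$. The group $G$ is a quotient of
\[\widehat G=\langle x,y\mid xyx=yxy,\ x^n\text{ central}\rangle .\]
The element $z=(xy)^3$ is central, and $\widehat G/\langle x^n,z\rangle=PSL_2(\Z/n)$. So $C_{\widehat G}(x)=\langle x,z\rangle$, and $M$ is determined by $q$ and the scalar $\lambda$ by which $z$ acts.

The orbit of $(x,y)$ has three elements, and $\mu\coloneqq\mu_O=-q^{-3}\lambda$. In $G$ we have $z^2x^{-12}\in G'\cap Z(G)\subset\Phi$, so $\mu^2=\pm q^6$ and $\bar\mu=1$. By \eqref{eq:rigid}, $\mu=1$. Hence $M$ is determined by $q$.

If $\bar q=1$, then \eqref{eq:rigid} with $y=x$ gives $q=-1$, and the cocycle is the constant $-1$. Otherwise $n=3$ and $\bar q$ has order $3$. Suppose that $q^3\ne1$. The cubes of the four basis vectors then span a module of primitive elements of $A$, on which $x$ has three different eigenvalues. Some composition factor does not centralize $\overline M$, and Theorem \ref{thm:HV}(a) gives $\bar q=1$, a contradiction. So $q$ has order $3$ and $\mu=1$. These are the invariants of the example of dimension $5184$ in \cite{HLV}. Theorem \ref{thm:simple} is proved. \qed

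\section{The core}\label{sec:core}

We return to the field $\ku$. A group generated by a finite union of conjugacy classes is finitely generated and has a centre of finite index.

\subsection{Semisimple modules}

\begin{lemma}\label{lem:special}
Let $\Gamma$ be finitely generated with centre of finite index. Let $V=\bigoplus_{i\in I}V_i\in\yd{\ku\Gamma}$ be finite-dimensional, with simple summands $V_i$, and with $\toba(V)$ of polynomial growth.
\begin{enumerate}[leftmargin=5ex,label=\rm{(\alph*)}]
\item Each $V_i$ centralizes all but at most $7$ of the other $V_j$.
\item If $\Gamma$ is non-abelian and generated by $\supp V$, $\theta\ge2$, and the Dynkin diagram is connected, then $\dim\toba(V)<\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $n$. The module $V$ is defined over a finitely generated subring of $\ku$. After inverting one element, reduction at any maximal ideal preserves the absolute simplicity of the $V_i$, the Dynkin diagram, and $\dim\toba^m(V)$ for $m\le n$. It does not increase any $\dim\toba^m(V)$. The residue field is finite and $\Gamma$ is residually finite. So the reduction $\overline V$ is realized over a finite quotient of $\Gamma$, which can be taken non-abelian if $\Gamma$ is. By Theorem \ref{thm:finiteRS}, $\overline V$ has a finite root system.

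In the Dynkin diagram of an irreducible finite root system of rank greater than $8$, every vertex has at most three neighbours \cite{CH}. Applied to $V_i$ and eight of its neighbours, this gives (a). For (b), take $n$ larger than the degrees of the finitely many Hilbert series in Theorem \ref{thm:HV}. Then $\toba^n(V)=0$.
\end{proof}

\begin{prop}\label{prop:nichols}
Let $\Gamma$ be solvable and let $V\in\yd{\ku\Gamma}$ be finite-dimensional and semisimple. If $\toba(V)$ has polynomial growth, then it is Noetherian.
\end{prop}

\begin{proof}
We show by induction on $\dim V$ that $V=V_{\rm d}\oplus V_{\rm f}$ as a braided vector space, where the two summands centralize each other, $V_{\rm d}$ is of diagonal type, and $\dim\toba(V_{\rm f})<\infty$.

Replace $\Gamma$ by the normal subgroup generated by $\supp V$; the module $V$ remains semisimple. If the Dynkin diagram is disconnected, apply induction to its components. The diagonal parts add up to a space of diagonal type, because the support of one component acts by scalars on each $\Gamma$-homogeneous piece of another. Let the diagram be connected. If $\Gamma$ is abelian, then $V=V_{\rm d}$. Otherwise $V=V_{\rm f}$, by Lemma \ref{lem:special}(b) if $\theta\ge2$ and by Theorem \ref{thm:simple} if $\theta=1$.

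Now $\toba(V)\simeq\toba(V_{\rm d})\otimes\toba(V_{\rm f})$ by \cite{Gr}, and this is a finite module over $\toba(V_{\rm d})$ on each side. The algebra $\toba(V_{\rm d})$ has a finite root system by \cite{AGI}, so it is Noetherian; see \cite[\S5.1]{AHV2}.
\end{proof}

\subsection{Degenerations}
Let $R$ and $\Gamma$ be as in Theorem \ref{thm:graded}. We replace $\Gamma$ by the subgroup generated by the support of a finite-dimensional generating submodule of $R$. Its centre $Z$ then has finite index.

By a \emph{degeneration} we mean the result of passing finitely many times to the graded object associated with a Hopf filtration by graded Yetter--Drinfeld submodules. A degeneration has the same Hilbert series as $R$. If it is left Noetherian, so is $R$.

Filter first by the powers of the augmentation ideal, and then by a composition series of the space of generators. So we may assume that $R$ is generated by a finite-dimensional semisimple module of primitive elements. Then $Z$ acts semisimply on $R$, and hence $R$ is a semisimple object.

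We recall the construction of the core from \cite[\S6]{AHV2}, in the form we need. Suppose that a degeneration $R_{n-1}$ agrees with a Nichols algebra $\toba(C^{<n})$ in degrees $<n$, where $C^{<n}$ is graded. The augmentation filtration turns $R_{n-1}$ into a pre-Nichols algebra of some $C^{<n}\oplus Q^n\oplus Q^{n+1}\oplus\cdots$. The kernel of its map onto the Nichols algebra vanishes below degree $n$, and its component $P$ of degree $n$ is primitive. Put $C^n=Q^n\oplus P$. Now take the coradical filtration. The result $R_n$ contains $\toba(C^{\le n})$, and agrees with it in degrees $\le n$ by counting dimensions. The \emph{core} is $C=\bigoplus_nC^n$. The Hilbert series of $\toba(C)$ is that of $R$.

For each filtration, the bar complex gives a spectral sequence from $\Tor^{\gr A}(\ku,\ku)$ to $\Tor^A(\ku,\ku)$, which is finite in each degree. Classes in $\Tor_1$ can only cancel against classes in $\Tor_2$. So, in the Grothendieck group,
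\[[\Tor_1^{\gr A}]-[\Tor_1^A]\le[\Tor_2^{\gr A}]-[\Tor_2^A].\]
Adding these inequalities along the degeneration $R_n$, we get
\begin{equation}\label{eq:tor}
[C^n]\le[\Tor_1^R(\ku,\ku)^n]+[\Tor_2^{\toba(C)}(\ku,\ku)^n].
\end{equation}

\begin{prop}\label{prop:core}
The core $C$ is finite-dimensional.
\end{prop}

\begin{proof}
Write $C=\bigoplus_lU_l$ with $U_l$ simple and homogeneous. Every finite partial sum has a Nichols algebra of polynomial growth.

\emph{Step 1. Finitely many $U_l$ generate a tensor category containing all the others.} To a simple module assign its \emph{type}: the coset of its support in $\Gamma/\Gamma'$, together with its character on $Z$. Types are multiplicative. Those of the $U_l$ lie in a finitely generated abelian group, since $R$ is affine. Only finitely many simple modules have trivial type, because $\Gamma'$ and $\Gamma/Z$ are finite.

Let $\mathcal C_m$ be generated by $U_1,\dots,U_m$ under tensor products, duals and summands. For large $m$, both the group of types of $\mathcal C_m$ and its set of simple objects of trivial type are independent of $m$. Given $U_l$, choose a simple $U\in\mathcal C_m$ of the same type. Then $U_l\otimes U^*\in\mathcal C_m$, and so $U_l\in\mathcal C_m$.

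\emph{Step 2.} Call $U_l$ \emph{transparent} if it centralizes all the summands, including itself. By Step 1 it suffices to test this on $U_1,\dots,U_m$. By Lemma \ref{lem:special}(a), almost all $U_l$ are transparent. A transparent summand has $q_{U_l}=\pm1$, and its Nichols algebra is a quantum affine space or a quantum exterior algebra, according to the sign. By polynomial growth the sign $+1$ occurs finitely often.

So $C=C_0\oplus W$, where $C_0$ is finite-dimensional and $W$ is a sum of transparent summands of sign $-1$. Moreover $\toba(C)\simeq\toba(C_0)\otimes\toba(W)$, and $\toba(W)$ is a quantum exterior algebra.

\emph{Step 3.} By Proposition \ref{prop:nichols}, the graded algebra $\toba(C_0)$ is finitely presented. The remaining relations of $\toba(C)$ are indexed by $C_0\otimes W$ and by a part of $W\otimes W$. Every simple summand $U$ of $W\otimes W$ has $q_U=+1$. So \eqref{eq:tor} gives
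\[[W^n]\le[(C_0\otimes W)^n]\qquad\text{for large }n.\]
Let $d$ bound the degrees in $C_0$. For large $n$, $W^n\ne0$ then implies $W^{n-j}\ne0$ for some $1\le j\le d$. If $W$ were infinite-dimensional, its degrees would thus have bounded gaps. Then $\toba(W)$ would contain $2^m$ independent elements of degree $O(m^2)$ for every $m$, contradicting polynomial growth.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:graded}]
For large $n$ the degeneration $R_n$ contains $\toba(C)$, by Proposition \ref{prop:core}, and has the same Hilbert series. So $R_n=\toba(C)$. This is Noetherian by Proposition \ref{prop:nichols}, hence $R$ is left Noetherian.
\end{proof}

\section{Pointed Hopf algebras}\label{sec:pointed}

The diagram of an affine pointed Hopf algebra need not be affine \cite{AHV2}. We therefore replace the coradical filtration by one adapted to a set of generators.

\begin{proof}[Proof of Theorem \ref{thm:main}]
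The group $\Gamma=G(H)$ is finitely generated \cite[Corollary 3.5]{Z} and has polynomial growth. So it is polycyclic-by-finite, by Gromov's theorem. Let $D$ be a finite-dimensional subcoalgebra generating $H$, with coradical filtration $(D_i)$. Put
\[F_n=\sum_{m\ge0}\ \sum_{i_1+\dots+i_m\le n}\ku\Gamma\,D_{i_1}\,\ku\Gamma\cdots\ku\Gamma\,D_{i_m}\,\ku\Gamma .\]
This is an exhaustive bialgebra filtration with $F_0=\ku\Gamma$. Hence $\gr_FH\simeq R\#\ku\Gamma$ for a graded Hopf algebra $R$ in $\yd{\ku\Gamma}$. The algebra $R$ is generated by the $\Gamma$-orbits of finitely many homogeneous elements, and $\GK\gr_FH\le\GK H<\infty$ by \cite[Lemma 6.5]{KL}.

We claim that every $R^n$ is finite-dimensional. Let $n$ be a minimal counterexample, and let $K_0$ be the subalgebra generated by $R^{<n}$. Then $R^n/K_0^n$ is a finitely generated $\ku\Gamma$-module of infinite dimension. So there are homogeneous $v_1,v_2,\ldots\in R^n$, independent modulo $K_0^n$, such that $v_j$ is obtained from one of finitely many fixed elements by applying an element of $\Gamma$ of word length at most $j$. Apply Lemma \ref{lem:indep} to $K_j=\ku\langle K_0,v_1,\dots,v_j\rangle$. It gives $2^m$ independent elements of $\gr_FH$ of length $O(m^2)$ in a fixed finite set of elements. This contradicts finite $\GK$.

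Thus $R$ is affine with finite $\GK$, and it is left Noetherian by Theorem \ref{thm:graded}. Then $R\#\ku\Gamma$ is left Noetherian \cite[Proposition 1.6]{P}, and so is $H$ \cite[Theorem 1.6.9]{MR}. The antipode of a pointed Hopf algebra is bijective, so $H$ is right Noetherian as well.
\end{proof}

\section{What remains to be done}\label{sec:remains}

In Sections \ref{sec:core} and \ref{sec:pointed}, solvability was used only to invoke Theorem \ref{thm:simple}. Together with Subsection \ref{ss:finite}, this gives the following reduction.

\begin{cor}
Suppose that some affine pointed Hopf algebra of finite $\GK$ is not Noetherian. Then there are a finite non-solvable group $G$ and a simple $M\in\yd{\ku G}$, whose support generates $G$, with $0<\GK\toba(M)<\infty$.
\end{cor}

So Question \ref{q:BG} has a positive answer for all pointed Hopf algebras if the next question has a negative one.

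\begin{question}
Can a simple Yetter--Drinfeld module, whose support generates a finite non-solvable group, have an infinite-dimensional Nichols algebra of finite $\GK$?
\end{question}

Our proof of Theorem \ref{thm:simple} needs a normal $p$-subgroup that is not hypercentral, and so it does not reach such groups. The semisimplification method of \cite{AAHLRV}, used there for the transpositions of $\mathbb S_6$, is a possible substitute. The `only if' part of the conjecture of \cite{AHV2} seems to need other ideas, because the Noetherian property, unlike growth, is not known to survive reduction modulo $p$.

\end{document}
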